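\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Spa}{\mathsf{Spa}}
\newcommand{\Div}{\mathsf{Div}}
\newcommand{\Des}{\mathsf{Des}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\es}{\emptyset}
\newcommand{\vn}{\mathbf{1}}

\title{Decomposing dense hypergraphs}
\author{Claude}
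\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An $F$-decomposition of a $k$-uniform hypergraph $G$ is a partition of its edges into copies of $F$. It can be prevented by a lack of space or by divisibility. We prove, for every $F$, that there are no other obstacles, provided these two are overcome by almost all induced subgraphs of some constant order. The host need not be symmetric, quasirandom or nearly complete, and the divisibility conditions need not be the classical ones. The space condition alone yields a packing that misses only $O(n^{k-1})$ edges, which is best possible.

This lifts Lang's framework for perfect tilings from vertices to edges, and it contains the existence of designs as a special case. As an application, we express the minimum codegree threshold for $F$-designs of all indices through its two linear relaxations:
\[
\delta(\Des_F)=\max\{\delta(\Spa_F),\,\delta(\Div_F)\}\,.
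\]
\end{abstract}

\maketitle

\section{Introduction}

When can the edges of a hypergraph $G$ be partitioned into copies of a fixed hypergraph $F$? If both are complete, this asks for Steiner systems, whose existence was proved by Keevash~\cite{Kee14}. Glock, K\"uhn, Lo and Osthus~\cite{GKLO} extended this to arbitrary $F$. These theorems concern hosts that are nearly complete or quasirandom. For a general dense host, one would like a short list of obstacles whose absence guarantees a decomposition.

For partitions of the \emph{vertex} set, such a list is known. Keevash and Mycroft~\cite{KM} and Han~\cite{Han} found it for perfect matchings. Answering a question of Freschi and Treglown~\cite{FT}, Lang~\cite{Lang} then showed that a hypergraph has a perfect tiling as soon as almost all of its small induced subgraphs overcome the barriers of space, divisibility and covering. This reduces tiling problems to linear ones, and it has since been used as a black box~\cite{DHLP}. Lang closes his paper by suggesting that subsampling may have further uses for designs.

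We establish the corresponding theory for partitions of the \emph{edge} set, for every $F$ and in every uniformity. Our main result, Theorem~\ref{thm:main}, has two parts. If almost all small induced subgraphs overcome the space barrier, then there is a packing whose leftover has the optimal order of magnitude. If they also exhibit no divisibility obstructions beyond those that $G$ is known to avoid, then there is a decomposition.

\subsection*{Thresholds for packings and designs}

We first describe the consequences for minimum degree conditions. A \emph{$k$-graph} is a $k$-uniform hypergraph. We identify it with its edge set and with the indicator vector of that set. Throughout, $F$ is a $k$-graph on $q>k$ vertices, none of them isolated. An \emph{$F$-packing} of $G$ is a set of edge-disjoint copies of $F$ in $G$. An \emph{$F$-design of index $\lambda$} is a multiset of copies of $F$ in $G$ that covers each edge exactly $\lambda$ times. For $\lambda=1$, this is an \emph{$F$-decomposition}.

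\subsubsection*{Space}
A \emph{fractional $F$-decomposition} writes $G$ as a non-negative real combination of copies of $F$ in $G$. Every design gives one after scaling.

\subsubsection*{Divisibility}
An \emph{integral $F$-decomposition} writes $G$ as an integer combination of copies of $F$ in $G$, with negative coefficients allowed. For a vector $v$ indexed by $k$-sets, let $\deg_v(Y)=\sum_{e\supseteq Y}v(e)$. For $0\le i\le k$, let $g_i$ be the greatest common divisor of $\deg_F(Y)$ over all $i$-sets $Y$. We call $v$ \emph{$F$-divisible} if $g_{|Y|}$ divides $\deg_v(Y)$ whenever $|Y|\le k$. This is necessary for an integral decomposition, but in a general host it is not sufficient.

\subsubsection*{Thresholds}
Let $k\ge2$, and write $\delta_{k-1}(G)$ and $\Delta(G)$ for the minimum and maximum degree of a $(k-1)$-set. The \emph{threshold} of a statement is the infimum of all $\delta\in[0,1]$ such that, for each $\mu>0$ and all large $n$, it holds for every $n$-vertex $k$-graph $G$ with $\delta_{k-1}(G)\ge(\delta+\mu)n$. Let $\delta(\Spa_F)$ be the threshold of `$G$ has a fractional $F$-decomposition'. Let $\delta(\Div_F)$ be the threshold of `if $G$ is $F$-divisible, then it has an integral $F$-decomposition'. Finally, let $\delta(\Des_F)$ be the supremum, over $\lambda\ge1$, of the thresholds of `if $\lambda G$ is $F$-divisible, then $G$ has an $F$-design of index $\lambda$'.

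\subsubsection*{Results}
By theorems of Haxell and R\"odl~\cite{HR} and of R\"odl, Schacht, Siggers and Tokushige~\cite{RSST}, a fractional decomposition yields a packing that misses $o(n^k)$ edges. Above the fractional threshold, we gain a full factor of $n$ without any assumption on divisibility.

\begin{theorem}\label{thm:packing}
For every $k$-graph $F$ and $\mu>0$, there is $C$ such that every $n$-vertex $k$-graph $G$ with $\delta_{k-1}(G)\ge(\delta(\Spa_F)+\mu)n$ has an $F$-packing that covers all but at most $Cn^{k-1}$ edges.
\end{theorem}

The order $n^{k-1}$ is optimal whenever $g_{k-1}\geq 2$. Indeed, if $G$ is complete and $g_{k-1}$ does not divide $n-k+1$, then every $(k-1)$-set lies in an uncovered edge.

Our second application is the analogue for designs of Lang's threshold formula for tilings.

\begin{theorem}\label{thm:threshold}
For every $k$-graph $F$, we have
\[
\delta(\Des_F)=\max\{\delta(\Spa_F),\,\delta(\Div_F)\}\,.
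\]
In particular, every large $F$-divisible $k$-graph above these two thresholds has an $F$-decomposition.
\end{theorem}

For graphs, reductions to the fractional problem are due to Barber, K\"uhn, Lo and Osthus~\cite{BKLO} and to Glock, K\"uhn, Lo, Montgomery and Osthus~\cite{GKLMO}. For hypergraph cliques, Henderson and Postle~\cite{HP} bounded the decomposition threshold by the maximum of the fractional threshold and an explicit term that comes from embedding absorbers. Theorem~\ref{thm:threshold} shows that absorbers never cost more than the linear relaxations do.

\subsection*{Overview}
We state the main result in Section~\ref{sec:framework} and prove it in Section~\ref{sec:proof}. Theorems~\ref{thm:packing} and~\ref{thm:threshold} are derived in Section~\ref{sec:applications}. Section~\ref{sec:conclusion} lists some open problems.

\section{A general framework}\label{sec:framework}

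\subsection*{Block systems}
From now on $k\ge1$. An \emph{$F$-system} $(G,\cH)$ consists of a $k$-graph $G$ on a vertex set $V$ and an arbitrary set $\cH$ of copies of $F$ in $G$, called \emph{blocks}. Packings and decompositions of the system may use blocks only. The choice of $\cH$ can encode orderings, orientations or colour patterns. For $S\subseteq V$, let $\Lambda(S)\le\Z^G$ be the lattice generated by the blocks inside $S$, and put $\Lambda=\Lambda(V)$. For $v\in\Z^G$ and $A\subseteq V$, let $v_A$ be the vector that agrees with $v$ on the edges containing $A$ and vanishes elsewhere.

\subsection*{Obstacles to decompositions}
Our space property asks for a fractional decomposition with a little room to spare.

\begin{definition}[Space]
A set $S\subseteq V$ satisfies $\Spa$ if every weighting of the edges of $G[S]$ with values in $[1-|S|^{-k},1]$ is a non-negative combination of blocks inside $S$.
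\end{definition}

We allow any divisibility conditions that are compatible with restriction to the edges through a set.

\begin{definition}[Divisibility]
A family of \emph{divisibility conditions} $D$ assigns to each $A\subseteq V$ with $|A|\le k$ a subgroup $D_A\le\Z^G$ of vectors supported on the edges containing $A$. We require that $\cH\subseteq D_\es$, and that $v_{A'}\in D_{A'}$ whenever $v\in D_A$ and $A\subseteq A'$.

A set $S\subseteq V$ satisfies $\Div(D)$ if, for each $A\subseteq S$ with $|A|\le k$, every vector of $D_A$ supported on $G[S]$ equals $w_A$ for some $w\in\Lambda(S)$.
\end{definition}

There are two main examples. In the \emph{classical conditions}, $D_A$ is defined by $g_{|Y|}\mid\deg_v(Y)$ for all $Y\supseteq A$ with $|Y|\le k$. The case $|A|=k$ of $\Div(D)$ then says that each edge lies in a block, so the covering barrier needs no separate treatment. In the \emph{intrinsic conditions}, $D_A=\{w_A\colon w\in\Lambda\}$. Then $\Div(D)$ says that $S$ has no divisibility obstructions other than those of the whole system.

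\subsection*{Robustness}
The next definition is modelled on~\cite{Lang}.

\begin{definition}[Robustness]
An $F$-system \emph{$s$-robustly} satisfies a property if, for each $A\subseteq V$ with $|A|\le k$, the set $A\cup W$ satisfies it for all but a proportion $s^{-8^k}$ of the $s$-sets $W\subseteq V\sm A$.
\end{definition}

The exponent is unimportant. In applications, the exceptional proportion is exponentially small in $s$.

\subsection*{Sufficient conditions}

\begin{theorem}[Main result]\label{thm:main}
For every $F$ and $s>q$, there are $C$ and $n_0$ such that the following holds. Let $(G,\cH)$ be an $F$-system on $n\ge n_0$ vertices that $s$-robustly satisfies $\Spa$.
\begin{enumerate}[\upshape(i)]
\item There is a packing that covers all but at most $Cn^{k-1}$ edges of $G$.
\item If the system also $s$-robustly satisfies $\Div(D)$, then it has a decomposition if and only if $G\in D_\es$.
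\end{enumerate}
\end{theorem}

For the intrinsic conditions, part (ii) says that an integral decomposition implies a true one. The existence of the former can be decided in polynomial time by solving a linear Diophantine system.

\subsection*{Related work}
For $k=1$, the blocks form a $q$-graph and decompositions are perfect matchings. Theorem~\ref{thm:main} is then a variant of Lang's theorem, without the homomorphic images permitted there. For complete $G$, it gives the existence of $F$-designs~\cite{GKLO,Kee14}; see Corollary~\ref{cor:designs}. Keevash~\cite{Kee18} proved a general decomposition theorem for hosts in which all bounded extensions can be realised. We make no such assumption.

Our proof follows the plan of reserve, nibble and absorber used by Delcourt and Postle~\cite{DP} and Keevash~\cite{Kee24}. From the former we take the idea of representing an edge by private `fake edges'. From the latter we take the idea of working modulo an integer with the help of local decoders. The trades in Lemma~\ref{lem:absorber} are like those in~\cite{DKP,Kee14}, and its inductive step adapts the transformers of~\cite{GKLO}. Building absorbers inside blow-ups of small induced subgraphs is Lang's idea. The main new ingredients are the roots of Section~\ref{sec:roots} and the sparse generating sets for arbitrary lattices in Section~\ref{sec:generators}.

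\section{Proof of the main result}\label{sec:proof}

\subsection*{Proof outline}
We set aside a sparse random subgraph $R$ and extend it to a sparse absorbing subgraph $T$. The nibble covers almost all of $G-T$, and the remaining edges are covered with the help of $R$. It remains to decompose what is left of $T$.

If the vertices of a small graph $J\in\Lambda$ can be replaced by clones, then $J$ has an absorber. The difficulty is that some vertices, pairs, triples and so on have no clones, and yet all edges through them must be covered. We therefore give each edge a \emph{root}, which is a subset relative to which its other vertices do have clones. For each root $A$, we build an absorber for the edges with root $A$. Its blocks also contain edges that miss part of $A$. These edges have smaller roots, and they are dealt with later.

The absorber at $A$ has to be sparse. To achieve this, we confine the edges with root $A$ to a small random vertex set, and we show that few random blocks generate the relevant lattice modulo a constant. Without the divisibility property, they still generate a subgroup of small index. This gives part (i).

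\subsection*{Details}
Throughout this section, $(G,\cH)$ is an $n$-vertex $F$-system that $s$-robustly satisfies $\Spa$, and $n$ is large. Implicit constants depend only on $F$ and $s$. Put
\[
M_i=\exp\big((\log n)^{1-2^{-i-1}}\big)\qquad\text{for }0\le i\le k+2.
\]
Thus $\log n=M_0^{o(1)}$, $M_i=M_{i+1}^{o(1)}$ and $M_{k+2}=n^{o(1)}$.

\begin{proposition}[Covering]\label{prp:cover}
There is $R\subseteq G$ with $\Delta(R)\le2n/M_{k+2}$ such that, whenever $R\subseteq T\subseteq G$ and $\Delta(T)\le n/M_1$, some packing covers all edges of $G-T$ and no edge of $T-R$.
\end{proposition}

\begin{proposition}[Absorption]\label{prp:absorb}
For every $R\subseteq G$ with $\Delta(R)\le2n/M_{k+2}$, there is $T$ with $R\subseteq T\subseteq G$ and $\Delta(T)\le n/M_1$ such that, for every $R'\subseteq R$, some packing of $T-R'$ misses only $O(n^{k-1})$ of its edges. If the system $s$-robustly satisfies $\Div(D)$, then we can also ensure that $T-R'$ has a decomposition whenever $T-R'\in D_\es$.
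\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $R$ from Proposition~\ref{prp:cover} and $T$ from Proposition~\ref{prp:absorb}. There is a packing whose uncovered edges form $T-R'$ for some $R'\subseteq R$. This gives (i). All blocks lie in $D_\es$, so $G\in D_\es$ is necessary for a decomposition, and it implies $T-R'\in D_\es$. This gives (ii).
\end{proof}

\subsection{Preliminaries}
We write \emph{w.h.p.} for `with probability $1-n^{-\omega(1)}$', so that polynomially many such events hold simultaneously.

\subsubsection*{Complexes}
An \emph{$m$-complex} on a set $U$ is a non-empty family of subsets of $U$ of size at most $m$, called \emph{faces}, that is closed under taking subsets. A vertex $x$ \emph{extends} a face $X$ if $X\cup\{x\}$ is a face. The complex is \emph{$\eps$-complete} if each face of size less than $m$ is extended by all but at most $\eps|U|$ vertices.

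\begin{lemma}[Pruning]\label{lem:prune}
Let $|U|=u$ and $0<\eps<1$, and let $\mathcal Z$ be a family of $z<(\eps u)^m$ subsets of $U$ of size $m$. Then there is an $O_m(\eps)$-complete $m$-complex on $U$ that contains no member of $\mathcal Z$ and, for each $h\le m$, contains all but $O_m(\eps^{-m}zu^{h-m})$ sets of size $h$.
\end{lemma}

\begin{proof}
Call a set $Y$ \emph{heavy} if it lies in at least $(\eps u)^{m-|Y|}$ members of $\mathcal Z$. The members of $\mathcal Z$ are heavy and $\es$ is not. Take as faces the sets of size at most $m$ with no heavy subset. By double counting, if $Y$ is not heavy, then $Y\cup\{x\}$ is heavy for at most $m\eps u$ vertices $x$. Moreover, there are at most $2^mz(\eps u)^{i-m}$ heavy $i$-sets. Both claims follow.
\end{proof}

\subsubsection*{Placing gadgets}
A list of sets of size at least $k$ is \emph{$\theta$-bounded} if each $(k-1)$-set lies in at most $\theta n$ of them. Then each $Y$ with $|Y|<k$ lies in at most $\theta n^{k-|Y|}$ of them.

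We shall repeatedly enlarge a graph $T$ by working through a list of \emph{tasks}. Each task has a \emph{base} $X$ of between $k$ and $O(1)$ vertices. It asks for a tuple $w$ of $O(1)$ vertices from a set of \emph{suitable} tuples. This set may depend on earlier choices, but it always contains a proportion at least $\beta$ of all tuples. Once $w$ is chosen, some $k$-subsets of $X\cup w$ that meet $w$ are added to $T$. We call $w$ \emph{fresh} if its entries are distinct and avoid $X$, and no $k$-subset of $X\cup w$ that meets $w$ is in $T$ already. For each task, we draw $K=\lceil\beta^{-1}\log^2n\rceil$ independent uniformly random candidates and choose the first that is suitable and fresh.

\begin{lemma}[Placement]\label{lem:place}
Let $\theta\ge n^{-1/2}$ and $K^{k+1}\theta=o(1)$. Suppose that the bases are $\theta$-bounded and that $\Delta(T)\le\theta n$ initially. Then w.h.p.\ all tasks succeed and $\Delta(T)=O(K^k\theta n)$ at the end.

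Suppose further that the tasks are partitioned in advance into groups of size at most $M$, indexed by a $\theta$-bounded list of sets. Add to each of these sets the vertices chosen in its group. Then w.h.p.\ the resulting list is $O((MK)^k\theta)$-bounded.
\end{lemma}

\begin{proof}
For the second statement, add the vertices of all candidates, whether chosen or not. The enlarged sets are independent. The expected number of them that contain a given $(k-1)$-set $Y$ is at most
\[
\sum_{Y'\subseteq Y}\theta n^{k-|Y'|}\,O(MK/n)^{|Y\sm Y'|}=O((MK)^k\theta n),
\]
and Chernoff's bound applies. With groups of size one, this shows that w.h.p.\ $\Delta(T)=O(K^k\theta n)=o(\beta n)$ throughout. While this bound holds, all but a proportion $o(\beta)$ of the tuples are fresh. So the next task fails with probability at most $(1-\beta/2)^K=n^{-\omega(1)}$.
\end{proof}

\subsection{Almost perfect packings}
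A $(q-k)$-set $X$ \emph{completes} an edge $e$ if $e\cup X$ is the vertex set of a block that has $e$ as an edge.

\begin{lemma}\label{lem:space}
There is an integer $N\ge2$, depending only on $F$ and $s$, such that the following hold.
\begin{enumerate}[\upshape(a)]
\item For each $e\in G$, at least half of the $s$-sets $W\subseteq V\sm e$ satisfy $N\vn_e\in\Lambda(e\cup W)$. We call these sets \emph{decoders} for $e$.
\item Each $e\in G$ is completed by $\Omega(n^{q-k})$ sets.
\item There is $R\subseteq G$ with $\Delta(R)\le2n/M_{k+2}$ such that each $e\in G$ lies in $n^{q-k-o(1)}$ blocks whose other edges are all in $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $S$ satisfies $\Spa$, then the blocks inside $S$ span $\mathbb R^{G[S]}$, so $\L(S):=\Lambda(S)$ has finite index in $\Z^{G[S]}$. There are finitely many systems on $s+k$ vertices, which gives (a). Each decoder contains a set that completes $e$, so (b) follows by double counting.

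For (c), put each edge into $R$ with probability $1/M_{k+2}$. The expected number of the blocks in question is $n^{q-k-o(1)}$. An edge with $i\ge1$ vertices outside $e$ affects this number by $O(n^{q-k-i})$, and the squares of these effects sum to $O(n^{2(q-k)-1})$. So McDiarmid's inequality applies.
\end{proof}

We use the following case of a theorem of Ehard, Glock and Joos~\cite{EGJ}.

\begin{theorem}\label{thm:nibble}
For each $h\ge2$, there is $\eps>0$ such that the following holds for large $d$. Let $H$ be an $h$-graph with at most $\exp(d^{\eps^2})$ edges, in which vertices have degree at most $d$ and pairs have degree at most $d^{1/2}$. Consider at most $\exp(d^{\eps^2})$ non-negative weightings $f$ of its edges, each with $f(H)\ge d^{3/2}\max f$. Then $H$ has a matching $\mathcal M$ with $f(\mathcal M)=(1\pm d^{-\eps})f(H)/d$ for each of them.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prp:cover}]
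Take $R$ from Lemma~\ref{lem:space}, and consider $T$ as in the statement. Call an $(s+k)$-set \emph{free} if it satisfies $\Spa$ and contains no edge of $T$. For $e\in G-T$, let $\nu(e)$ count the free sets containing $e$. Since $\Delta(T)=o(n)$ and $s^{-8^k}<(s+k)^{-k}$, we have
\[
\big(1-(s+k)^{-k}\big)\tbinom{n-k}{s}\le\nu(e)\le\tbinom{n-k}{s}.
\]
So in each free set, the weighting $e\mapsto1/\nu(e)$ is a non-negative combination of blocks. Summing over the free sets gives a fractional decomposition $w$ of $G-T$. Each block lies in $O(n^{s+k-q})$ free sets, so $w(B)=O(n^{k-q})$.

Keep each block $B$ with probability $n^{1/2}w(B)$, and regard the kept blocks as a hypergraph $H$ whose vertices are the edges of $G-T$. W.h.p., all vertices of $H$ have degree $n^{1/2}\pm n^{1/3}$. Two edges of $G$ span at least $k+1$ vertices, so w.h.p.\ all pairs have degree at most $n^{1/4}$. Apply Theorem~\ref{thm:nibble} with $d=n^{1/2}+n^{1/3}$ and the weightings $B\mapsto\deg_B(Y)$, for all $(k-1)$-sets $Y$ of degree at least $n^{1/2}$ in $G-T$. We obtain a packing of $G-T$ whose leftover $L$ has $\Delta(L)\le n^{1-\gamma}$ for a constant $0<\gamma\le1/2$.

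Finally, for each $e\in L$, we choose a block containing $e$ whose other edges are in $R$. Lemma~\ref{lem:place}, started from the empty graph with $\theta=n^{-\gamma}$ and $\beta=n^{-o(1)}$, makes these blocks edge-disjoint.
\end{proof}

The rest of this section proves Proposition~\ref{prp:absorb}.

\subsection{Boosting}\label{sec:boost}
In this subsection, we assume that the system $s$-robustly satisfies $\Div(D)$. We show that the divisibility property passes to large random sets, even when a few blocks are forbidden.

Let $|A|\le k$, and let $\cK$ be a $(q-|A|)$-complex on a set $W\subseteq V\sm A$. We say that $\cK$ \emph{generates at $A$} if each $v\in D_A$ supported on edges $e$ with $e\sm A\in\cK$ is an integer combination of vectors $B_A$, where $B\in\cH$, $A\subseteq V(B)$ and $V(B)\sm A\in\cK$. The set $W$ \emph{generates at $A$} if the complete complex on $W$ does. This is the case when $A\cup W$ satisfies $\Div(D)$.

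\begin{observation}\label{obs:eliminate}
Let $W'\subseteq W$. Suppose that, for each face $C\subseteq W\sm W'$ of $\cK$ with $|A\cup C|\le k$, including $C=\es$, the complex $\{X\subseteq W'\colon C\cup X\in\cK\}$ generates at $A\cup C$. Then $\cK$ generates at $A$.
\end{observation}

\begin{proof}
Let $v$ be as in the definition, and call $e\sm(A\cup W')$ the \emph{trace} of $e$. We clear the traces $C$ in order of decreasing size. When we reach $C$, the vector $v_{A\cup C}\in D_{A\cup C}$ is supported on edges with trace $C$. By assumption, it equals $\sum c_BB_{A\cup C}$ for blocks inside $A\cup C\cup W'$ with $V(B)\sm A\in\cK$. Subtracting $\sum c_BB_A$ from $v$ clears the trace $C$, and otherwise changes only edges whose trace is a proper subset of $C$.
\end{proof}

\begin{lemma}[Booster]\label{lem:boost}
Let $|A|\le k$ and $t=2^is\le n-k$. A uniformly random $t$-set $W\subseteq V\sm A$ fails to generate at $A$ with probability at most $s^{-\sqrt{t/s}}$.
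\end{lemma}

\begin{proof}
Let $f_j(t)$ be the largest failure probability for $j\le|A|\le k$, and let $f_{k+1}=0$. Put $c_j=2k4^j$ and $x=t/s$. We show by induction on $i$ that $f_j(t)\le s^{-c_j\sqrt x}$. For $i=0$, this follows from $c_k\le8^k$.

For $i\ge1$, take independent uniform $(t/2)$-sets $W_1,W_2\subseteq V\sm A$, and extend their union at random to a $t$-set $W$. By Observation~\ref{obs:eliminate}, $W$ can fail only in two cases. Either both $W_1$ and $W_2$ fail at $A$, or some $W_h$ fails at $A\cup C$ for a non-empty $C\subseteq W\sm W_h$. Each pair $W_h\subseteq W$ is uniformly distributed, so
\[
f_j(t)\le f_j(t/2)^2+2t^kf_{j+1}(t/2).
\]
As $s\ge3$ and $x\ge2$, we have $2t^k\le s^{2k\sqrt x}\le s^{c_j\sqrt x}$. The right side is therefore at most $2s^{-\sqrt2c_j\sqrt x}\le s^{-c_j\sqrt x}$.
\end{proof}

Put $\eps(t)=\exp(-\sqrt{\log t})$. Call $W\subseteq V\sm A$ \emph{resilient at $A$} if every $\eps(|W|)$-complete $(q-|A|)$-complex on $W$ generates at $A$.

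\begin{lemma}[Resilience]\label{lem:resilient}
Fix $\gamma>0$. Let $|A|\le k$ and $\exp((\log n)^\gamma)\le t\le n-|A|$. Then w.h.p.\ a uniformly random $t$-set $W\subseteq V\sm A$ is resilient at $A$.
\end{lemma}

\begin{proof}
We use downward induction on $|A|$, for all $\gamma$ at once. Choose $t'$ of the form $2^is$ between $\tau=\exp((\log t)^{1/3})$ and $2\tau$. Call a $t'$-set $W'$ \emph{useful} if it generates at $A$ and is resilient at each $A'$ with $A\subsetneq A'\subseteq V\sm W'$ and $|A'|\le k$. By Lemma~\ref{lem:boost} and induction, a random $t'$-subset of $V\sm A$ is useful w.h.p. By Markov's inequality, w.h.p.\ at least half of the $t'$-subsets of $W$ are useful. We claim that every such $W$ is resilient.

Let $\cK$ be an $\eps(t)$-complete $(q-|A|)$-complex on $W$, and let $W'\subseteq W$ be a random $t'$-set. With probability $1-O((t')^q\eps(t))=1-o(1)$, the complex $\cK$ is complete on $W'$. By Hoeffding's inequality, with probability at least $1-t^q\exp(-\sqrt{t'})=1-o(1)$, each face of $\cK$ of size less than $q-|A|$ is extended by all but $\eps(t')t'$ vertices of $W'$. So some useful $W'$ has both properties, and Observation~\ref{obs:eliminate} applies.
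\end{proof}

\subsection{Absorbers in blow-ups}
This subsection is independent of the system. Let $0\le h<m$, and let $\mathcal C$ be a collection of $h$-graphs, each on $m$ vertices of a finite set $X$. Isolated vertices are allowed. Give each $x\in X$ an infinite class of \emph{clones} that includes $x$. A \emph{lift} of $C\in\mathcal C$ is obtained by replacing each vertex of $C$ with one of its clones.

\begin{lemma}[Absorber Lemma]\label{lem:absorber}
Let $v$ be an integer combination of members of $\mathcal C$ whose entries lie in $\{0,\pm1\}$. Then there are finite families $\cP^+$ and $\cP^-$ of lifts with $\sum\cP^+-\sum\cP^-=v$ such that
\begin{enumerate}[\upshape({A}1)]
\item each of the two families is edge-disjoint, and no $h$-subset of $X$ is covered by both;
\item any two lifts in $\cP^+\cup\cP^-$ share at most $h$ vertices, and each has at most $h$ vertices in $X$.
\end{enumerate}
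\end{lemma}

\begin{proof}
We use induction on $h$. If $h=0$, then the only possible edge is $\es$, and at most one lift, disjoint from $X$, is needed. Let $h\ge1$.

We first describe how to \emph{split} a lift $C$. Take a prime $p\ge m$ and distinct $a_x\in\mathbb F_p$ for $x\in V(C)$. Identify $V(C)\times\mathbb F_p$ with a set of clones, where $(x,0)=x$ and the others are new. A polynomial $P$ gives a lift on the vertices $(x,P(a_x))$. By interpolation, the polynomials of degree less than $h$ cover each lifted edge of $C$ exactly once. So do the monic polynomials of degree $h$. The zero polynomial gives $C$ itself. We may therefore replace $C$ by the lifts of the monic polynomials of degree $h$, with the sign of $C$, and the lifts of the non-zero polynomials of smaller degree, with the opposite sign. The edges of $C$ are covered as before, and each new edge is covered once with each sign. The new lifts share at most $h$ vertices with each other and with $V(C)$.

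Splitting all lifts, each with its own new clones, preserves (A1) and yields (A2). So it suffices to achieve (A1). Write $v$ as a signed sum of members of $\mathcal C$, and split every term. Now only $h$-subsets of $X$ can violate (A1), and each lift contains at most one of them. For each such set $e$, pair off as many positive and negative lifts with edge $e$ as possible. At most one remains. Each pair $C^+,C^-$ satisfies $V(C^+)\cap V(C^-)=e$. We replace it by lifts that avoid the edge $e$.

Let $Y=V(C^+)\cup V(C^-)$. Fix $x\in e$ and a new clone $x'$ of $x$. Let $L^+$ and $L^-$ be the links of $x$ in $C^+$ and $C^-$. These are $(h-1)$-graphs on $m-1$ vertices. Apply the induction hypothesis to $L^+-L^-$ on the set $Y\sm\{x\}$, using new clones, to obtain families $\cQ^+$ and $\cQ^-$. Each $Q\in\cQ^+\cup\cQ^-$ extends by $x$ or by $x'$ to a lift of $C^+$ or $C^-$, which we denote by $xQ$ or $x'Q$. Let $\widetilde C^\pm$ be $C^\pm$ with $x$ replaced by $x'$. The new positive and negative lifts are
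\[
x\cQ^+\cup x'\cQ^-\cup\{\widetilde C^+\}\qquad\text{and}\qquad x\cQ^-\cup x'\cQ^+\cup\{\widetilde C^-\}.
\]
Their signed sum is $C^+-C^-$.

We check that the positive family is edge-disjoint; the negative family is symmetric. For edges through $x$, this follows from (A1) for $\cQ^+$. For edges through $x'$, note that each edge of $\cQ^-$ inside $Y$ belongs to $L^-\sm L^+$. Any other edge of $xQ$ or $x'Q$ is an $h$-subset of $V(Q)$. By (A2), it determines $Q$ and is not contained in $Y$.

Inside $Y$, the two families cover exactly $C^+-e$ and $C^--e$. All their other edges contain a vertex that is private to this pair. So treating all pairs in this way gives (A1).
\end{proof}

Let $r=(2^q+N+1)q+s$. There are finitely many instances of Lemma~\ref{lem:absorber} with $|X|\le r$. Fix $b$ such that each of them can be solved with $b$ clones of every vertex.

\subsection{Roots}\label{sec:roots}
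For each $A\subseteq V$ with $|A|\le k$, we define an $O(1/M_1)$-complete $(r-|A|)$-complex $\cK_A$ on $V$ whose faces avoid $A$. We proceed by induction on $|A|$. Put $m=r-|A|$. Let $\cK_A^-$ consist of the sets $X\subseteq V\sm A$ with $|X|\le m$ such that
\begin{equation}\label{eq:minus}
C\cup X\in\cK_{A'}\quad\text{whenever}\quad A'\subsetneq A,\ \ C\subseteq A\sm A'\ \text{ and }\ C\in\cK_{A'}.
\end{equation}
This complex is $O(1/M_1)$-complete. Taking $C=\es$ shows that $\cK_A^-\subseteq\cK_{A'}$ for $A'\subsetneq A$.

A \emph{box} on an $m$-set $X=\{x_1,\dots,x_m\}\in\cK_A^-$ is an $m\times b$ array of distinct vertices $x_{i,h}$ with $x_{i,1}=x_i$ and the following property. For all $h_1,\dots,h_m$, the set $\{x_{1,h_1},\dots,x_{m,h_m}\}$ lies in $\cK_A^-$, and the map that fixes $A$ and sends $x_i$ to $x_{i,h_i}$ takes each block inside $A\cup X$ to a block. Call $X$ \emph{poor} if it has fewer than $M_1^{-mb^m-1}n^{(b-1)m}$ boxes.

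We claim that fewer than $(n/M_1)^m$ sets are poor. Otherwise, order each poor set $X$ and colour it by the labelled system on $A\cup X$. Some colour class has density $\Omega(M_1^{-m})$ in $V^m$. By $m$ applications of Jensen's inequality, as in~\cite{Erd}, there are $\Omega(M_1^{-mb^m}n^{bm})$ arrays all of whose transversals lie in this class. Only $O(n^{bm-1})$ of them repeat a vertex. The others are boxes on poor sets, which is a contradiction.

Let $\cK_A$ be the intersection of $\cK_A^-$ with the complex that Lemma~\ref{lem:prune} provides for the poor sets. This completes the definition.

Next, for each $A$, let $Q_A$ contain each vertex with probability $1/M_{|A|+2}$, where all choices are independent. Put
\[
V_A=(V\sm A)\cap\bigcap_{A'\subsetneq A}Q_{A'}\qquad\text{and}\qquad U_A=V_A\cap Q_A.
\]
Thus $U_A\subseteq V_A\subseteq U_{A'}$ for $A'\subsetneq A$. Both $U_A$ and $V_A$ are binomial random subsets of $V\sm A$ of density $n^{-o(1)}$. By McDiarmid's inequality, the number of members of a fixed family of $h$-tuples inside such a set is w.h.p.\ within $n^{h-1/3}$ of its mean. So w.h.p.\ the following hold for all $A$, with $j=|A|$ and $U\in\{U_A,V_A\}$.
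\begin{enumerate}[({U}1)]
\item We have $|V_A|\ge nM_{j+1}^{-O(1)}$ and $n^{1-o(1)}\le|U_A|\le2n/M_{j+2}$.
\item Each face of $\cK_A$ of size less than $r-j$ is extended by all but $O(|U|/M_1)$ vertices of $U$.
\item For each edge $e\supseteq A$, a proportion $\Omega(1)$ of the $(q-k)$-subsets of $U$ complete $e$, and a proportion $\Omega(1)$ of the $s$-subsets of $U$ are decoders for $e$.
\item Each $(r-j)$-set in $\cK_A$ has at least $M_1^{-O(1)}|U|^{(b-1)(r-j)}$ boxes whose other vertices lie in $U$.
\end{enumerate}

For $A\subseteq Y$ with $|Y|\le k$, write $A\preceq Y$ if $Y\sm A\in\cK_A$ and $Y\sm A\subseteq U_A$. Call $Y$ a \emph{root} if $A\preceq Y$ holds only for $A=Y$.

\begin{observation}\label{obs:root}
For each $k$-set $e$, there is a unique root $\rho(e)$ with $\rho(e)\preceq e$. It contains every root that is a subset of $e$, and it is contained in every $A$ with $A\preceq e$.
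\end{observation}

\begin{proof}
By~\eqref{eq:minus}, the relation $\preceq$ is transitive. So a minimal set $A$ with $A\preceq e$ is a root. Both $\cK_A$ and $U_A$ grow as $A$ shrinks. Hence $A\preceq e$ and $Y\subseteq e$ imply $A\cap Y\preceq Y$. If $Y$ is a root, then this forces $Y\subseteq A$. All claims follow.
\end{proof}

\subsection{Sparse generating sets}\label{sec:generators}
For $|A|<k$, let $E_A=\{e\in G\colon A\preceq e\}$. If $A$ is a root, then these are the edges with root $A$. A block $B$ is \emph{generic at $A$} if $A\subseteq V(B)$ and $V(B)\sm A$ is a face of $\cK_A$ inside $U_A$. In this case $B_A\subseteq E_A$.

\begin{lemma}[Generators]\label{lem:generators}
The sets $Q_A$ can be chosen such that {\upshape(U1)--(U4)} hold and each $A$ with $j=|A|<k$ has a family $\cB_A$ of generic blocks with the following properties, where $\Gamma_A=N\Z^{E_A}+\langle B_A\colon B\in\cB_A\rangle$.
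\begin{enumerate}[\upshape({B}1)]
\item Each $k$-set containing $A$ lies in the vertex sets of at most $M_0^{O(1)}$ members of $\cB_A$.
\item For each $j$, the list of the sets $V(B)$, over all $j$-sets $A$ and all $B\in\cB_A$, is $(M_{j+1}^{O(1)}/M_{j+2})$-bounded.
\item We have $\log|\Z^{E_A}/\Gamma_A|=O(n^{k-j-1})$.
\item If the system $s$-robustly satisfies $\Div(D)$, then $\Gamma_A=D_A\cap\Z^{E_A}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $A$, and write $E=E_A$, $U=U_A$ and $u=|U|$. We may assume (U1)--(U4). In the case of (B4), we may also assume that $U$ is resilient at $A$, by Lemma~\ref{lem:resilient}.

Consider any family of generic blocks and the corresponding group $\Gamma$. Call a $(q-j)$-set $X\subseteq U$ \emph{missing} if some generic block $B$ on $A\cup X$ has $B_A\notin\Gamma$. Let $z$ be the number of missing sets. We claim that
\begin{equation}\label{eq:index1}
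\log_2|\Z^E/\Gamma|=O(zu^{k-q}+u^{k-j-1}),
\end{equation}
and that, in the case of (B4),
\begin{equation}\label{eq:index2}
\log_2|(D_A\cap\Z^E)/\Gamma|\le M_0^{O(1)}zu^{k-q}.
\end{equation}
Note that $\Gamma\le D_A$, because $N\vn_e\in\Lambda$ for every edge $e$.

To prove~\eqref{eq:index1}, call $X\subseteq U\sm e$ \emph{good} for $e\in E$ if it completes $e$ to a generic block $B$ with $B_A\in\Gamma$. By (U2) and (U3), there is a constant $\gamma>0$ such that all but $O(zu^{k-q})$ edges of $E$ have at least $\gamma u^{q-k}$ good sets. Order $U$ at random, and call $e$ \emph{reducible} if some good set precedes all vertices of $e\sm A$. Then $e$ is congruent modulo $\Gamma$ to a combination of edges with an earlier first vertex. So the irreducible edges generate $\Z^E/\Gamma$, a group of exponent dividing $N$.

Suppose that $e$ has at least $\gamma u^{q-k}$ good sets. The first vertex of $e\sm A$ is in position $i+1$ with probability at most $k/u$. Given this, its predecessors form a uniformly random $i$-subset of $U\sm e$. This set can be coupled to contain $\lfloor i/q\rfloor$ independent uniform $(q-k)$-subsets of $U\sm e$. So $e$ is irreducible with probability at most
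\[
\frac ku\sum_{i\ge0}(1-\gamma)^{\lfloor i/q\rfloor}=O(1/u).
\]
Since $|E|\le u^{k-j}$, some ordering has $O(zu^{k-q}+u^{k-j-1})$ irreducible edges. This gives~\eqref{eq:index1}.

To prove~\eqref{eq:index2}, let $\eps=M_0^{-2}$. If $z\ge(\eps u)^{q-j}$, then the trivial bound $N^{|E|}$ on the index suffices. Otherwise, apply Lemma~\ref{lem:prune} to the missing sets, and intersect the resulting complex with $\cK_A$. By (U2), this gives an $O(\eps)$-complete $(q-j)$-complex $\cK$ on $U$. As $\eps(u)\ge1/M_0$, it generates at $A$. Let $E'=\{e\in E\colon e\sm A\notin\cK\}$, so that $|E'|\le M_0^{O(1)}zu^{k-q}$. No face of $\cK$ is missing, so each vector of $D_A\cap\Z^E$ that vanishes on $E'$ lies in $\Gamma$. Hence $(D_A\cap\Z^E)/\Gamma$ is a quotient of a subgroup of $\Z^{E'}$, and its order is at most $N^{|E'|}$. This gives~\eqref{eq:index2}.

We now sample $\ell$ independent uniform $(q-j)$-sets $X\subseteq U$ and let $\cB_A$ consist of all generic blocks on the sets $A\cup X$. As the samples are revealed, consider the potentials
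\[
\max\big\{0,\big\lfloor\log_2|\Z^E/\Gamma|-C_1u^{k-j-1}\big\rfloor\big\}\qquad\text{and}\qquad\big\lfloor\log_2|(D_A\cap\Z^E)/\Gamma|\big\rfloor.
\]
Here $C_1$ is the implicit constant in~\eqref{eq:index1}, and the second potential is used only for (B4). Let $\Phi$ be either of them. If $\Phi>0$, then sampling a missing set lowers $\Phi$ by at least one. By~\eqref{eq:index1} and~\eqref{eq:index2}, this happens with probability at least $z/u^{q-j}\ge\Phi M_0^{-C_2}u^{j-k}$ for a constant $C_2$. Take $\ell=\lceil M_0^{C_2+1}u^{k-j}\rceil$. At the end, $\Phi$ has expectation $O(n^ke^{-M_0})$. So (B3) and (B4) hold w.h.p. By Chernoff's bound, w.h.p.\ each $(k-j)$-set lies in at most $M_0^{C_2+2}$ samples, which gives (B1).

For (B2), fix $j$ and a $(k-1)$-set $Y$. Condition on the sets $Q_{A'}$ with $|A'|<j$. This determines $V_A$ for all $j$-sets $A$, and we may assume that these satisfy (U1). Let $Z_A$ count the samples $X$ at $A$ with $Y\subseteq A\cup X$. Redefine $Z_A=0$ if $|U_A|$ violates (U1) or some $(k-j)$-set lies in more than $M_0^{C_2+2}$ samples. W.h.p.\ this changes nothing. The variables $Z_A$ are independent, and by symmetry each sample is uniformly distributed in $V_A$. If $|A\cap Y|=i$, it follows that
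\[
\mathbb E Z_A\le\frac{M_0^{O(1)}n^{k-j}}{M_{j+2}}\Big(\frac q{|V_A|}\Big)^{k-1-i}\le\frac{M_{j+1}^{O(1)}}{M_{j+2}}\,n^{1-j+i}.
\]
There are $O(n^{j-i})$ such sets $A$. So $\sum_AZ_A$ has mean at most $nM_{j+1}^{O(1)}/M_{j+2}$. If $A\not\subseteq Y$, then $|Y\sm A|\ge k-j$ and $Z_A\le M_0^{O(1)}$, so Chernoff's bound applies to the sum of these terms. Each of the $O(1)$ sets $A\subseteq Y$ has $Z_A\le M_0^{O(1)}|U_A|\le nM_0^{O(1)}/M_{j+2}$. Hence (B2) holds w.h.p.
\end{proof}

\subsection{Absorption}

\begin{proof}[Proof of Proposition~\ref{prp:absorb}]
Fix the outcome of Lemma~\ref{lem:generators}. Starting from $T=R$, we enlarge $T$ in rounds $j=k,k-1,\dots,0$. Each edge of $T$ is either \emph{loose} or \emph{owned} by a root. The edges of $R$ are loose. We ensure that each loose edge added in round $j$ has a root of size less than $j$, and that after round $j$
\[
\Delta(T)\le nM_{j+1}^{O(1)}/M_{j+2}.
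\]
In particular, $\Delta(T)\le n/M_1$ at the end. In round $j$, we apply Lemma~\ref{lem:place} with $\theta=M_{j+1}^{O(1)}/M_{j+2}$ and $\beta=M_{j+1}^{-O(1)}$, which satisfy its assumptions. By freshness, no edge is added twice.

We use the following consequence of~\eqref{eq:minus} and Observation~\ref{obs:root}.
\begin{equation}\label{eq:side}
\text{If $|f|=k$, $A\not\subseteq f$ and $f\sm A$ is a face of $\cK_A^-$ inside $V_A$, then $\rho(f)\subsetneq A$.}
\end{equation}
Indeed, these assumptions give $f\cap A\preceq f$.

\subsubsection*{Round $k$}
For each $e\in R$ that is its own root, we choose a fresh face of $\cK_e$ inside $V_e$ that completes $e$ to a block $B^e$. This is possible by (U1)--(U3) and Lemma~\ref{lem:place}. We add the other edges of $B^e$ as loose edges. By~\eqref{eq:side}, their roots have size less than $k$.

\subsubsection*{Round $j<k$: tokens}
For each root $A$ of size $j$, take $N$ labelled copies of each $B\in\cB_A$. For each copy and each $e\in B_A$, we choose a fresh set $w\subseteq V_A$ that completes $e$ to a block $B'$. The graph $B'_A-e$ is a \emph{token for $e$}. We add its edges to $T$, owned by $A$.

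A \emph{bundle at $A$} is a graph of one of three kinds:
\begin{enumerate}[(a)]
\item the union of all tokens that belong to one copy of a block $B\in\cB_A$;
\item an edge $e\in E_A$ together with one token for $e$;
\item the union of $N$ tokens for the same edge $e$.
\end{enumerate}
Its \emph{span} consists of $V(B)$ in case (a), or $e$ in cases (b) and (c), together with the sets $w$ of its tokens. A span has at most $r-s$ vertices. We require that each span, after deleting $A$, is a face of $\cK_A$.

To arrange this, we maintain the requirement for the parts of the spans chosen so far. By (B1), a token belongs to $M_0^{O(1)}$ bundles. By (U2), these rule out a proportion $M_0^{O(1)}/M_1=o(1)$ of the sets $w\subseteq V_A$. So by (U1) and (U3), a proportion $M_{j+1}^{-O(1)}$ of all tuples is suitable. The bases $e$ are bounded by (B2), and Lemma~\ref{lem:place} places all tokens.

We apply the second part of that lemma twice. First we group the tokens by copies of blocks $B$, indexed by $V(B)$. Then we group them by pairs $(A,e)$, indexed by $e$. Each span lies in one of the enlarged sets, and each enlarged set accounts for $M_0^{O(1)}$ bundles. So the list of all spans is $(M_{j+1}^{O(1)}/M_{j+2})$-bounded.

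\subsubsection*{Round $j<k$: absorbers}
Each bundle $J$ at $A$ now gives a task whose base is its span. We extend the span to a set $A\cup X$, where $X\subseteq V_A$ is an $(r-j)$-set in $\cK_A$. In case (c), we ask that $X$ contains a decoder for $e$. We also choose a box on $X$ inside $V_A$. By (U1)--(U4), a proportion $M_{j+1}^{-O(1)}$ of all tuples is suitable, so Lemma~\ref{lem:place} applies. We now specify which edges are added.

In the three cases, $J$ equals
\[
\textstyle\sum B'_A-B_A,\qquad B'_A\qquad\text{or}\qquad\sum B'_A-N\vn_e,
\]
where $B'$ ranges over the blocks that define its tokens. So $J=v_A$ for some $v\in\Lambda(A\cup X)$. Apply Lemma~\ref{lem:absorber} with $h=k-j$ to the link of $A$ in $J$, taking for $\mathcal C$ the links of $A$ in the blocks $B$ with $A\subseteq V(B)\subseteq A\cup X$. The box turns the resulting lifts into families $\cP^+_J$ and $\cP^-_J$ of blocks.

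By (A1), the edges of $\cP_J^-$ that contain $A$ are distinct, and they form a graph $O_J$ with no edge inside $A\cup X$. The edges of $\cP_J^+$ that contain $A$ are also distinct, and they form $O_J\cup J$. Any other edge of these blocks has more than $k-j$ vertices outside $A$. By (A2), it lies in only one of the blocks and is not inside $A\cup X$. We add $O_J$ to $T$, owned by $A$, and we add these other edges as loose edges. By~\eqref{eq:side} and the definition of a box, their roots have size less than $j$. This completes the construction of $T$.

Note the resulting flexibility. We may \emph{select} any bundles at $A$ that have no token or edge in common, and take $\cP^+_J$ for the selected bundles and $\cP_J^-$ for all others. This covers every $O_J$, the selected bundles and some of the loose edges that were added for $A$. In particular, selecting all bundles of kind (a) shows that
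\begin{equation}\label{eq:idle}
\begin{minipage}{0.85\textwidth}
the edges owned by $A$, together with some edges whose roots have size less than $|A|$, have a decomposition.
\end{minipage}
\end{equation}

\subsubsection*{The packing}
Let $R'\subseteq R$. We pack $T-R'$ by treating the roots in order of decreasing size. When treating $A$, we cover or discard the edges owned by $A$ and all remaining loose edges with root $A$. The only other edges that we use are loose edges added for $A$. These have smaller roots, so they are still available. If a root of size $k$ is an edge $e\in R-R'$, then we use the block $B^e$.

Let $A$ be a root of size $j<k$, and let $L\subseteq E_A$ be the set of remaining loose edges with root $A$. A minimal generating set of a finite group has size at most the binary logarithm of its order. So by (B3), there are integers $0\le c_B<N$ and a vector $y$, supported on $O(n^{k-j-1})$ edges, with
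\begin{equation}\label{eq:solve}
L\equiv y+\sum_{B\in\cB_A}c_BB_A\pmod N.
\end{equation}
We take $y=0$ if $L\in\Gamma_A$.

For each $B\in\cB_A$, select the bundles of kind (a) for $N-c_B$ of its copies, and \emph{release} the tokens of the other $c_B$ copies. Suppose that $y(e)=0$. Then the number of released tokens for $e$ is congruent modulo $N$ to $1$ if $e\in L$, and to $0$ otherwise. If $e\in L$, select a bundle of kind (b) using one of them. Partition the rest into bundles of kind (c) and select these. If $y(e)\ne0$, we select as many bundles of kind (c) as possible from the released tokens. We then discard the remaining fewer than $N$ tokens, and also $e$ if $e\in L$.

Thus $O(n^{k-j-1})$ edges are discarded at $A$. Summing over all roots gives $O(n^{k-1})$ discarded edges in total.

\subsubsection*{The decomposition}
Finally, suppose that the system $s$-robustly satisfies $\Div(D)$ and that $T-R'\in D_\es$. We show inductively that nothing is discarded. When we reach a root $A$ of size $j<k$, the graph $T'$ of uncovered edges lies in $D_\es$. Hence $T'_A\in D_A$.

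By Observation~\ref{obs:root}, the root of an edge containing $A$ contains $A$. Larger roots have been treated, so the loose edges of $T'_A$ are exactly those of $L$. The other edges of $T'$ are those owned by the untreated roots $A'$, which have size at most $j$. Let $O$ be the graph owned by one of these. The additional edges in~\eqref{eq:idle} have roots of size less than $j$, so they do not contain $A$. Hence $O_A=v_A$ for some $v\in\Lambda$, and so $O_A\in D_A$.

Subtracting these vectors from $T'_A$ gives $L\in D_A$. By (B4), we have $L\in\Gamma_A$. So $y=0$ in~\eqref{eq:solve}, and nothing is discarded at $A$.
\end{proof}

\section{Applications}\label{sec:applications}
In this section, $k\ge2$, the blocks are all copies of $F$ in $G$, and $D$ denotes the classical conditions.

\subsection{Complete hypergraphs}
An \emph{$h$-octahedron} is given by distinct vertices $x_1,x_1',\dots,x_h,x_h'$. It is the signed sum of the $2^h$ sets with one vertex from each pair, where the sign is given by the parity of the number of primed vertices. We use the following theorem of Graver and Jurkat~\cite{GJ}: if an integer vector on the $h$-subsets of a set of size at least $2h$ has degree zero at every $(h-1)$-set, then it is an integer combination of $h$-octahedra. The next lemma is a standard consequence. We include its proof because we need it for all $A$.

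\begin{lemma}\label{lem:complete}
If $G$ is complete and $|S|\ge q+k$, then $S$ satisfies $\Div(D)$.
\end{lemma}

\begin{proof}
Let $v\in D_A$ be supported in $S$. For $i=|A|,\dots,k$ in turn, we subtract vectors $w_A$ with $w\in\Lambda(S)$ to make the degrees of all $i$-sets containing $A$ vanish. After the last step, $v=0$.

At step $i$, regard these degrees as a vector on the $h$-subsets of $S\sm A$, where $h=i-|A|$. It is divisible by $g_i$, and its own degrees vanish by the previous step. So it is $g_i$ times an integer combination of $h$-octahedra. (For $h=0$, this is trivial.)

Fix an octahedron and an $i$-set $Y\subseteq V(F)$. Embed $F$ into $S$ so that $Y$ is mapped to $A\cup\{x_1,\dots,x_h\}$ and the primed vertices are avoided. Let $w$ be the alternating sum of the $2^h$ copies obtained by replacing vertices $x_l$ with $x'_l$. On the $i$-sets containing $A$, the degrees of $w$ form $\deg_F(Y)$ times the octahedron. On smaller sets containing $A$, they vanish. Varying $Y$ gives $g_i$ times the octahedron, which completes the step.
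\end{proof}

We recover the theorems of Keevash~\cite{Kee14} and of Glock, K\"uhn, Lo and Osthus~\cite{GKLO} for complete hosts.

\begin{corollary}\label{cor:designs}
Every large $F$-divisible complete $k$-graph has an $F$-decomposition.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main} and Lemma~\ref{lem:complete}, it suffices to show that a set $S$ of large size $m$ satisfies $\Spa$. By Lemma~\ref{lem:complete}, $\vn_e$ is a rational combination of blocks within any $(q+k)$-set containing $e$. Averaging over these sets, a block that meets $e$ in $i$ vertices gets a coefficient $O(m^{i-q})$. A block meets $O(m^{k-i})$ edges in $i$ vertices. So a vector with entries of absolute value at most $m^{-k}$ is a combination of blocks with coefficients $O(m^{-q})$. This is dominated by the uniform fractional decomposition, whose coefficients are $\Theta(m^{k-q})$.
\end{proof}

\subsection{Minimum degree thresholds}
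Suppose that $\delta_{k-1}(G)\ge(\delta+\mu)n$ and $|A|\le k$, and let $W\subseteq V\sm A$ be a random $s$-set. By Hoeffding's inequality, $S=A\cup W$ satisfies
\begin{equation}\label{eq:inherit}
\delta_{k-1}(G[S])\ge(\delta+\mu/2)|S|
\end{equation}
with probability at least $1-s^{-8^k}$, provided that $s$ is large in terms of $k$ and $\mu$. This is a case of the Inheritance Lemma in~\cite{Lang}.

\begin{lemma}\label{lem:degspace}
For each $\mu>0$, the vertex set of every large $k$-graph $G$ with $\delta_{k-1}(G)\ge(\delta(\Spa_F)+\mu)n$ satisfies $\Spa$.
\end{lemma}

\begin{proof}
The graphs $G$ and $G-e$, for $e\in G$, have fractional decompositions. A weighting $y$ with values in $[1-n^{-k},1]$ is their convex combination in which $G-e$ has coefficient $1-y(e)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:packing}]
By~\eqref{eq:inherit} and Lemma~\ref{lem:degspace}, applied with $\mu/2$, there is $s$ such that every large host $s$-robustly satisfies $\Spa$. Apply Theorem~\ref{thm:main}(i), and increase $C$ to account for small $n$.
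\end{proof}

The definition of $\delta(\Div_F)$ concerns only the vector $G$ itself. We next extend it to all divisible vectors and all sets $A$. Put $\delta=\max\{\delta(\Spa_F),\delta(\Div_F)\}$.

\begin{lemma}\label{lem:degdiv}
For each $\mu>0$, every large $k$-graph $G$ with $\delta_{k-1}(G)\ge(\delta+\mu)n$ has the following properties.
\begin{enumerate}[\upshape(a)]
\item Each $v\in\Z^G$ is congruent modulo $\Lambda$ to a subgraph $L\subseteq G$ with $\Delta(L)\le n/M_1$.
\item The vertex set of $G$ satisfies $\Div(D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
As above, $G$ robustly satisfies $\Spa$. Take $N$ and $R$ from Lemma~\ref{lem:space}. Modulo $\Lambda$, each edge is congruent to a vector supported on $R$. So $v\equiv-\sum_{e\in R}c_e\vn_e$ with $0\le c_e<N$. Use Lemma~\ref{lem:place}, with $\beta=\Omega(1)$, to choose $c_e$ blocks through each $e\in R$ whose other edges are all distinct. These other edges form the graph $L$ in (a).

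For (b), first let $v\in D_\es$. By (a), we have $G-v\equiv L$ for a subgraph $L$ with $\Delta(L)=o(n)$. Then $G-L\equiv v$ is an $F$-divisible graph above the threshold $\delta(\Div_F)$. So $G-L\in\Lambda$, and hence $v\in\Lambda$.

Now let $v\in D_A$. By Lemma~\ref{lem:complete}, there is an $F$-divisible vector $w$ on the complete $k$-graph with $w_A=v$. Suppose that $w(f)\ne0$ for some $f\notin G$. Then there is a vertex $a\in A\sm f$. The graph obtained from $G$ by adding $f$ and deleting $a$ has a fractional decomposition, so it contains a copy of $F$ through $f$. Subtracting $w(f)$ times this copy clears $f$. It changes neither $w_A$ nor the value of $w$ on any other non-edge. We may thus assume that $w\in D_\es=\Lambda$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Taking $\lambda=1$ shows that $\delta(\Des_F)\ge\delta(\Div_F)$. For $\lambda=g_0\cdots g_k$, the vector $\lambda G$ is always $F$-divisible. Hence $\delta(\Des_F)\ge\delta(\Spa_F)$.

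For the upper bound, let $\delta_{k-1}(G)\ge(\delta+\mu)n$ with $n$ large. By~\eqref{eq:inherit} and Lemmas~\ref{lem:degspace} and~\ref{lem:degdiv}, applied with $\mu/2$, the system $s$-robustly satisfies $\Spa$ and $\Div(D)$ for some $s=s(F,\mu)$. So Theorem~\ref{thm:main}(ii) settles the case $\lambda=1$.

Now fix $\lambda\ge2$, and suppose that $\lambda G$ is $F$-divisible. By Lemma~\ref{lem:degdiv}(a), there is $L\subseteq G$ with $\Delta(L)\le n/M_1$ such that $G-L$ is $F$-divisible. Use Lemma~\ref{lem:place} to choose a family $\cP$ of $\lambda-1$ blocks through each edge of $L$, such that their other edges are distinct and form a graph $L'$ with $\Delta(L')=o(n)$. Then
\[
\lambda G=(\lambda-1)(G-L)+(G-L')+\textstyle\sum\cP.
\]
It follows that $G-L'$ is $F$-divisible. By the case $\lambda=1$, both $G-L$ and $G-L'$ have $F$-decompositions. Together with $\cP$, they give the required design.
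\end{proof}

\section{Conclusion}\label{sec:conclusion}
Theorem~\ref{thm:main} turns decomposition problems in dense hosts into a linear program and a lattice computation. We close with some questions that it leaves open.

\subsection*{Index one}
Theorem~\ref{thm:threshold} places the threshold for $\lambda=1$ between $\delta(\Div_F)$ and $\max\{\delta(\Spa_F),\delta(\Div_F)\}$. We have not shown that it equals the upper bound for every $F$. The reason is that $\delta(\Spa_F)$ ranges over all hosts, whereas index one constrains only the divisible ones. Does the formula hold for $\lambda=1$ when the fractional threshold is restricted to divisible hosts?

\subsection*{Partite hosts}
Our space property forces $\Lambda$ to have full rank. This excludes problems such as triangle decompositions of tripartite graphs, where the degrees satisfy linear equations. It would be desirable to prove Theorem~\ref{thm:main} relative to the real span of the blocks. Does part (i) already follow from a fractional decomposition whose weights are all $O(n^{k-q})$?

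\subsection*{Complexity}
When the intrinsic conditions hold robustly, decomposability can be decided in polynomial time. Is this true under the space property alone?

\end{document}
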